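# An Inverse Theorem for the Gowers Test, Uniform in the Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study functions $f:\mathbb F_2^n\to\mathbb F_2$ that pass the Gowers test for degree $d$ with probability $1/2+\epsilon$. Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman analyzed this test with constants independent of $d$ when the acceptance probability is close to $1$. The inverse theorem of Tao and Ziegler allows every $\epsilon>0$, but its constants depend on $d$. We prove an inverse theorem with both features: $f$ has correlation at least $c(\epsilon)>0$ with a nonclassical polynomial of degree $d$, for all $d$ and $n$.

The binary expansion of $d$ governs how much more is true. Classical polynomials suffice unless $d$ lies just below a power of two, and for large $d$ this exception is necessary. For almost all $d$, the function is in fact $o(1)$-close to a classical polynomial of degree $d$. For these degrees the test rejects far functions with probability $1/2-o(1)$, which is optimal.

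The main ingredient is a classification of biased alternating multilinear forms of arbitrary order in terms of Pfaffians and determinants.

## 1 Introduction

Suppose a function passes a low-degree test slightly more often than a random function does. Must it resemble a polynomial, to an extent that does not fade as the degree grows? Two lines of work each answer half of this question.

### 1.1 Gowers norm

Let $V=\mathbb F_2^n$. We regard $M\in V^k$ as a linear map $\mathbb F_2^k\to V$, and put
$$\Delta_Mf(x)=\sum_{y\in\mathbb F_2^k}f(x+My),\qquad \operatorname{adv}_k(f)=\mathbb E_{x,M}(-1)^{\Delta_Mf(x)}=\|f\|_{U^k}^{2^k}.$$
The Gowers test for degree $d=k-1$ accepts if $\Delta_Mf(x)=0$. Its acceptance probability is $(1+\operatorname{adv}_k(f))/2$.

The classical inverse conjecture asserted that a constant advantage forces correlation with a polynomial of degree $d$. It holds for $d\le2$ [Sam] and fails for $d=3$ [GT, LMS]. Tao and Ziegler [TZ, Theorem 1.10] proved it for *nonclassical* polynomials, which are maps $P:V\to\mathbb R/\mathbb Z$ whose derivatives of order $d+1$ vanish. They showed that if $\operatorname{adv}_{d+1}(f)\ge\epsilon$, then some such $P$ satisfies $|\mathbb E(-1)^fe^{-2\pi iP}|\ge c(\epsilon,d)>0$.

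Recent work improves the dependence on $\epsilon$ for fixed $d$. There are polynomial bounds for $d=2$ [GGMT] and $d=3$ [GP], and quasipolynomial bounds in high characteristic [Mil26].

### 1.2 Local testing of Reed–Muller codes

Let $\delta_d(f)$ be the relative distance from $f$ to the polynomials of degree at most $d$. Improving on Alon et al. [AKKLR], Bhattacharyya et al. [BKSSZ] proved that the test rejects with probability $\Omega(\min\{2^d\delta_d(f),1\})$. Extensions to other fields appear in [HSS, KM]. These results are uniform in $d$, but they give structure only when the advantage is close to $1$.

The authors of [BKSSZ] raised the possibility of treating every acceptance probability above $1/2$. They showed that the counterexamples of [GT, LMS] obstruct this whenever $d+1\ge4$ is a power of two. That leaves open the other degrees, and also the nonclassical version.

### 1.3 Main result

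**Theorem 1.** *For every $\epsilon>0$ there is a $C$ such that the following hold for all $d,n\ge1$ and all $f:\mathbb F_2^n\to\mathbb F_2$ with $\operatorname{adv}_{d+1}(f)\ge\epsilon$.*

1. *Some nonclassical polynomial $P$ of degree at most $d$ satisfies $|\mathbb E(-1)^fe^{-2\pi iP}|\ge1/C$.*
2. *If none of $d+1,\dots,d+C$ is a power of two, then $\delta_d(f)\le1/2-1/C$.*
3. *If each of $d+1,\dots,d+C$ has at least $C$ ones in binary, then $\delta_d(f)\le\epsilon$.*

Appendix A shows that the exception in part 2 is needed. Thus, along a sequence of degrees tending to infinity, the classical inverse conjecture holds uniformly *if and only if* the distance from $d$ up to the next power of two tends to infinity.

It matters that $f$ is Boolean. For complex-valued functions, nonclassical polynomials are necessary for every $d\ge3$ [BSST]. Our proof uses compactness and gives no explicit value of $C$.

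### 1.4 The optimal rejection probability

The integers $d$ for which each of $d+1,\dots,d+\lceil\log\log d\rceil$ has at least $\log\log d$ ones have density one. Part 3 therefore gives the following.

**Corollary 2.** *As $d\to\infty$ through a set of density one, the Gowers test rejects every $f$ with $\delta_d(f)\ge0.1$ with probability $1/2-o(1)$.*

No function is rejected with probability above $1/2$. The lower bound also holds for the test of [AKKLR], which uses independent directions and rejects at least as often.

### 1.5 Biased alternating forms

The *bias* of a multilinear form $\sigma$ over $\mathbb F_2$ is $\mathbb E(-1)^\sigma\ge0$. If $f$ has degree at most $D$, then $M\mapsto\Delta_Mf$ is an alternating form, which we call the *top form* of $f$. Its bias is $\operatorname{adv}_D(f)$. Biased forms of fixed order have bounded partition rank [Mil19, CY]. We need a description that is uniform in the order.

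Exterior algebras are commutative in characteristic two. For a form $Q$ of degree at least two, the divided power $\gamma_\mu(Q)$ is the sum of all products of $\mu$ distinct terms of $Q$. We put $\exp Q=\sum_\mu\gamma_\mu(Q)$. For a $2$-form, the values of $\gamma_\mu(Q)$ are Pfaffians.

A form has *Pfaffian type* with complexity $C$ if it equals
$$\sum_{I,\mu}R_{I,\mu}\wedge\bigwedge_{i\in I}\ell_i\wedge\gamma_\mu(Q).\tag{1}$$
Here $Q$ is a $2$-form, $\ell_1,\dots,\ell_j$ are any number of linear forms, $I\subseteq[j]$ omits at most $C$ indices, and $\deg R_{I,\mu}\le C$.

**Theorem 3.** *For every $\epsilon>0$ there is a $C$ with the following property. Every alternating form over $\mathbb F_2$ of bias at least $\epsilon$, of any order, is a sum of at most $C$ forms of Pfaffian type with complexity $C$, over an extension field of size at most $C$.*

### 1.6 Technique

We first show that, on a flat of bounded codimension, $f$ is a polynomial of degree $d+O(1)$ plus noise of density $O(2^{-d})$. The identity $\ell^2=\ell$ drives this step, and the theorem of [BKSSZ] completes it.

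Next we classify the top form. Grassmann expansion [KMS] supplies many differential equations for it, and their solutions are polynomials times exponentials of quadratics. Grassmann expansion was used earlier for Reed–Muller testing in [KM]. Treating forms of high rank as free variables follows [TZ, ESS].

Finally we realize Pfaffians by the binary digits of integer-valued quadratics, which generalizes the examples of [GT, LMS]. The $i$th digit has degree at most $2^{i+1}$. This is where powers of two enter.

**Organization of this paper.** Section 2 deduces Theorem 1 from three lemmas. Section 3 proves them. Appendix A treats tightness.

## 2 Proof of Main Theorem

### 2.1 Preliminaries

**Conventions.** As in [TZ], we work in the ultraproduct of a hypothetical sequence of counterexamples. A quantity is *bounded* if it is at most an ordinary constant, and *appreciable* if it is at least an ordinary positive constant. The symbols $o(1)$ and $\approx$ refer to infinitesimals. "Almost every" refers to Loeb measure, which is countably additive and satisfies Fubini's theorem.

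We use *overspill*: a first-order statement that holds for every unbounded $C$ holds for some bounded $C$. In particular, if each member of a limit family admits an ordinary constant bound, then one constant works for all members.

The integer $k$ is unbounded, and $N,m,D$ denote integers of the form $k+O(1)$. Adding dummy variables preserves the hypotheses of Theorems 1 and 3, and fixing those variables recovers the conclusions. So we assume that $n$ exceeds any prescribed function of $k$. Linear dependencies among $O(k)$ random vectors then have probability below $2^{-k^2}$, and we ignore them.

A form is *biased* if its bias is appreciable. A function is *sparse* if its support has density $O(2^{-k})$. Let $\mathcal A_N$ be the set of functions with appreciable $\operatorname{adv}_N$.

**Quoted results.** Besides the inverse theorem for fixed $d$, we use the following.

- **(T1)** If $\operatorname{adv}_m(f)\approx1$, then $\delta_{m-1}(f)=o(2^{-m})$ [BKSSZ].
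- **(T2)** For multilinear forms, $\operatorname{bias}(\sigma+\sigma')\ge\operatorname{bias}(\sigma)\operatorname{bias}(\sigma')$, and restricting arguments to subspaces does not decrease bias [Lov]. A biased trilinear form has bounded partition rank [Mil19], so it vanishes on a product of subspaces of bounded codimension.
- **(T3)** A biased alternating form of bounded degree is, on a subspace of bounded codimension, a bounded sum of products of divided powers of alternating forms of lower degree [TZ, statement ML($s$) with $p=2$].
- **(T4)** In the Grassmann graph, two $\ell$-dimensional subspaces are adjacent if they share a hyperplane. A *zoom* $(U,W)$ consists of the vertices $A$ with $U\subseteq A\subseteq W$. Its *order* is $\dim U+\operatorname{codim}W$. For every $\alpha>0$ there are $\eta>0$ and $r$ such that the following holds for $\ell$ large and $n$ large in terms of $\ell$. If $S$ contains at most half the vertices, and a random step from $S$ stays in $S$ with probability at least $\alpha$, then $S$ has density at least $\eta$ in a zoom of order at most $r$ [KMS].

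**Levels.** Expand a bounded function $\Phi:V^N\to\mathbb R$ in the characters $Y\in\mathbb F_2^N\otimes V^*$. Group them by the smallest subspace $E$ with $Y\in E\otimes V^*$. This gives an orthogonal decomposition $\Phi=\sum_E\Phi_E$, with $\mathbb E[\Phi\mid M|_H]=\sum_{E\subseteq H}\Phi_E$. Put $W_a(\Phi)=\sum_{\dim E=a}\|\Phi_E\|_2^2$.

Suppose $\Phi$ is $GL_N$-invariant. Then $\Phi_E(M)=\beta(M|_E)$ for a $GL_a$-invariant function $\beta$ on $V^a$, and $W_a\asymp2^{aN}\mathbb E\beta^2$ for bounded $a$. Averaging over subspaces $H$ of bounded codimension $i\ge1$ gives
$$\mathbb E\,\mathbb E[\Phi\mid M|_H]^2\approx\sum_aW_a2^{-ia},\qquad \operatorname{Var}\mathbb E[\Phi\mid M|_H]\le2^{-i}\operatorname{Var}\Phi.\tag{2}$$
By uniqueness of power series, these second moments determine each $W_a$ up to $o(1)$.

An *$N$-flat* is an affine map $B:\mathbb F_2^N\to V$, or equivalently a linear map on $\mathbb F_2^{N+1}$. The same argument proves (2) for affine-invariant functions of flats, with $H$ a subflat. Taking adjoints gives the *sampling bound*: the mean of $\Phi$ over the $N$-subflats of a random $(N+t)$-flat has variance at most $2^{-t}\operatorname{Var}\Phi$.

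**Syndromes.** For a flat $B$, put $\sigma_B(g)=\sum_yg(y)f(B(y))$. Let $\sigma_B^t(\ell_1,\dots,\ell_t)=\sigma_B(\ell_1\cdots\ell_t)$, a multilinear form in affine functions. For bounded $t\ge1$ and a random $(N+t)$-flat,
$$\mathbb E\operatorname{bias}(\sigma_B^t)\approx\operatorname{adv}_N(f),\qquad\operatorname{Var}\operatorname{bias}(\sigma_B^t)\le2^{-t}+o(1).\tag{3}$$

**Proposition 4.**

- *(a) $\mathcal A_N$ is a vector space containing the sparse functions, and $\mathcal A_N\subseteq\mathcal A_{N+1}$.*
- *(b) $\operatorname{adv}_{N-1}(\Delta_uf)\ge\operatorname{adv}_N(f)-o(1)$ for every $u\in V$.*
- *(c) Over the cosets $Y$ of a subspace of bounded codimension, the geometric mean of $\operatorname{adv}_N(f|_Y)$ is at least $\operatorname{adv}_N(f)-o(1)$.*
- *(d) If $f\in\mathcal A_N$ and $\lambda$ is affine, then $\lambda f\in\mathcal A_{N+1}$.*

**Proof.** (a) Take two members of $\mathcal A_N$. By (3), for large $t$ both of their forms $\sigma_B^t$ are biased for most $B$. Their sum is then biased by (T2). For a sparse function, $\sigma_B^2$ almost always has bounded rank. The inclusion is monotonicity of the Gowers norms.

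(b) Take a random $(N+1)$-flat that sends a fixed direction $e$ to $u$. Write $\sigma_B(\ell)=\ell(z)$ with $z\in\mathbb F_2^{N+2}$. Average $(-1)^{\ell(z)}$ first over $\ell(e)=0$, and then over $\ell(e)=1$. This gives
$$\operatorname{adv}_{N-1}(\Delta_uf)\approx\Pr[z=0]+\Pr[z=e],\qquad\operatorname{adv}_N(f)=\Pr[z=0]-\Pr[z=e].$$

(c) Almost every $N$-flat visits all the cosets equally often. Condition on its image in the quotient and apply the Gowers–Cauchy–Schwarz inequality.

(d) For nonconstant $\lambda$ we have $\operatorname{adv}_{N+1}(\lambda f)\approx\operatorname{adv}_N(f|_{\lambda=1})$, which is appreciable by (c). ∎

**Digits.** An *integer quadratic* $q$ is a nonnegative integer plus a sum, taken in $\mathbb Z$, of products of two $\{0,1\}$-valued affine functions. Its $i$th binary digit is the coefficient of $t^{2^i}$ in $(1+t)^q\bmod2$, and so has degree at most $2^{i+1}$. The function $q/2^J\bmod1$ is a nonclassical polynomial of degree at most $J+1$ [TZ, Lemma 1.7].

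Call a function *digital* if it is almost everywhere determined by boundedly many polynomials of bounded degree, together with the digits with $2^{i+1}\le k+O(1)$ of boundedly many integer quadratics. Call $k$ *generic* if every integer $k+O(1)$ has unboundedly many ones.

If $k$ is generic, let $\mathcal G$ be the space of functions that vanish almost everywhere. Otherwise let $\mathcal G$ be the space of digital functions.

### 2.2 Key Lemmas

The first lemma reduces the problem to polynomials of slightly higher degree.

**Lemma 5.** *For every constant $\epsilon>0$ there is a constant $C$ with the following property. If $\operatorname{adv}_k(f)\ge\epsilon$, then on some flat of codimension at most $C$, the function $f$ is within distance $C2^{-k}$ of a polynomial of degree at most $k+C$.*

The second is the limit form of Theorem 3. It implies that theorem, which is trivial for bounded order.

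**Lemma 6.** *A biased alternating form of degree $D$ is a bounded sum of forms of Pfaffian type with bounded complexity, over a field of bounded size.*

The third lets us subtract a top form without losing the advantage at a lower order.

**Lemma 7.** *Every biased alternating form of degree $D$ is the top form of a polynomial in $\mathcal A_N\cap\mathcal G$.*

**Proof of Theorem 1.** Suppose one part fails for some $\epsilon$. Take a limit of counterexamples as $C\to\infty$, and put $k=d+1$. Then $k$ is unbounded, by [TZ] for part 1 and by hypothesis for parts 2 and 3. In part 2, no power of two lies in $[k,k+O(1)]$. In part 3, $k$ is generic, because the number of ones is subadditive.

*Peeling.* Call a function *nearly polynomial* if it is a polynomial of degree at most $k+O(1)$ plus a sparse function. We claim:

$(*)$ A nearly polynomial member of $\mathcal A_N$ is a polynomial of degree less than $N$ plus a member of $\mathcal G$.

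By Proposition 4(a) we may discard the sparse part. If the remaining degree is $D\ge N$, then the top form is biased. Subtracting the polynomial from Lemma 7 lowers the degree and keeps us in $\mathcal A_N$. Boundedly many such steps prove $(*)$.

*Covering.* Fix a small constant $\delta>0$. We find a subspace $W$ of bounded codimension such that $f$ is nearly polynomial on a $1-2\delta$ fraction of its cosets.

Start with $W=V$. By Proposition 4(c), all but a $\delta$ fraction of the cosets have advantage at least $(\epsilon/2)^{1/\delta}$. Apply Lemma 5 to those among them on which $f$ is not yet nearly polynomial, and intersect $W$ with the directions of the resulting flats. Until the goal is reached, each round covers a further measure $\delta2^{-C}$, where $C$ depends only on $\epsilon$ and $\delta$. So the process stops after boundedly many rounds.

*Sewing.* Write $V=\mathbb F_2^b\times W$, and let $\Omega\subseteq\mathbb F_2^b$ index the good cosets. For nonzero $h:\mathbb F_2^b\to\mathbb F_2$, put $f_h(w)=\sum_vh(v)f(v,w)$. This is a $b$-fold derivative of $hf$, so Proposition 4 gives $f_h\in\mathcal A_{k-b+\deg h}$.

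Choose a basis, adapted to the degree filtration, of the functions supported on $\Omega$. For each member $h$, statement $(*)$ gives a polynomial $P_h\in f_h+\mathcal G$ of degree less than $k-b+\deg h$. Extend to an adapted basis of all functions, put $P_h=0$ on the new members, and extend linearly. The degree bound now holds for all $h$.

Let $P(v,w)=P_{1_{\{v\}}}(w)$. The coefficient of $\prod_{i\in S}v_i$ in $P$ is $P_h$ with $h=\prod_{i\notin S}(1+v_i)$, so it has degree less than $k-|S|$. Hence $\deg P<k$. On the good cosets, $f=P+g$ for some $g\in\mathcal G$.

*Conclusion.* If $k$ is generic, then $\delta_d(f)\le2\delta+o(1)$, and all three conclusions hold.

Otherwise suppose $g$ uses $r$ integer quadratics. Their digits with $2^{i+1}\le k/(4r)$ have total degree at most $k/2$, and only boundedly many other digits are used. For each setting of those other digits, $g$ is a polynomial of degree less than $k$. So $P+g$ is a function of boundedly many polynomials of degree at most $d$, and of at most one *exceptional* digit of each quadratic, namely one with $2^{i+1}\in[k,k+O(1)]$.

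If there is no exceptional digit, then $(-1)^{P+g}$ is a bounded linear combination of classical phases of degree at most $d$. Its correlation with $(-1)^f$ is at least $1-4\delta-o(1)$. So one of these phases has appreciable correlation with $(-1)^f$. This proves part 2.

Now suppose digit $i$ of $q$ is exceptional. Digit $i-1$ has degree at most $d$. Once it is fixed, the two values of digit $i$ place $q/2^{i+1}$ in two separated arcs of $\mathbb R/\mathbb Z$. The sign of digit $i$ is therefore one of two fixed smooth functions of $q/2^{i+1}$, which is a nonclassical polynomial of degree at most $i+2\le d$. Smooth functions have absolutely summable Fourier coefficients, so the preceding argument proves part 1. ∎

## 3 Analysis of the Gowers test

### 3.1 Lemma 5: From functions to polynomials

Call $f$ *tame at $m$* if the following holds for every bounded $c\ge2$ and almost every $(m+c)$-flat $B$. There is a subspace $Z_B\subseteq\mathbb F_2^{m+c+1}$ of bounded dimension such that $\sigma_B^c(\ell_1,\dots,\ell_c)$ depends only on the restrictions $\ell_i|_{Z_B}$.

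**Claim 8.** *If $\operatorname{adv}_k(f)\ge\epsilon$, then $f$ is tame at $m=k+s$, for a constant $s=s(\epsilon)$.*

**Proof.** Given $B$, let $[g]$ be the class of the bilinear form $(\ell,\ell')\mapsto\sigma_B(\ell\ell'g)$ modulo forms of bounded rank. Call $B$ *wild* if $[1]\ne0$. The subflat $\{\ell_1=\dots=\ell_t=1\}$ is wild exactly when $[\ell_1\cdots\ell_t]\neq0$. We have
$$[g]\ne0\ \Longrightarrow\ [\mu g]\ne0\text{ for almost every affine }\mu.\tag{4}$$
Otherwise $\sigma_B(\ell\ell'\mu g)$ is a biased trilinear form. By (T2) it vanishes when $\ell,\ell',\mu$ lie in some subspace of bounded codimension. Setting $\mu=\ell$ gives $[g]=0$.

By (4), a wild $(k+s+2)$-flat has $\operatorname{bias}(\sigma_B^{s+2})\approx0$. By (3), we can choose $s$ so that at most $1/8$ of the $(m+2)$-flats are wild.

Now let $B$ have dimension $m+2+t$. Suppose $[g]\neq0$ for some $g$ of degree $j\le t$, and take $j$ minimal. The multilinear map $[\ell_1\cdots\ell_j]$ is nonzero, and it is alternating because $\ell^2=\ell$.

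The vectors that contract a nonzero alternating $i$-linear map to zero form a subspace of codimension at least $i$. So our map is nonzero with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. By (4), more than $1/4$ of the $(m+2)$-subflats of $B$ are wild.

By the sampling bound, such $B$ have measure $O(2^{-t})$. The other $B$ have no wild $(m+2)$-subflat. Letting $t$ grow shows that wild $(m+2)$-flats have measure zero. Hence, for each $t$, almost every $B$ has $[g]=0$ for all $g$ of degree at most $t$.

It remains to consider a symmetric $c$-linear form all of whose bilinear slices have bounded rank. We show by induction on $c$ that it vanishes whenever its first argument lies in some subspace of bounded codimension. The case $c=2$ is clear.

Merge the middle $c-2$ arguments into one tensor. By induction, fixing the last argument leaves a matrix of bounded rank. So the resulting trilinear form is biased, and it vanishes on some $X_0\times Y_0\times L_0$ of bounded codimensions. Choose boundedly many pure tensors spanning modulo $Y_0$, and boundedly many vectors spanning modulo $L_0$. Each gives a slice of bounded rank. Intersect $X_0$ with the left kernels of these slices. ∎

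A *pattern* consists of a bounded $c\ge0$ and a polynomial $h$ of degree at most $c$ in boundedly many variables. With $N=m+c$, it defines a $GL_N$-invariant function
$$\Phi(M)=\mathbb E_{x,\ell}(-1)^{\sum_yh(\ell(y))f(x+My)},$$
where $\ell$ is a random affine map on $\mathbb F_2^N$. If $L$ is a random affine map on $V$, then
$$\mathbb E\Phi\approx\mathbb E_L\operatorname{adv}_N\big(f\cdot(h\circ L)\big).\tag{5}$$
Call $f$ *saturated* if $\mathbb E[\Phi\mid M\in W^N]\approx\mathbb E\Phi$ for every pattern and every subspace $W$ of bounded codimension.

**Claim 9.** *If $f$ is tame at $m$ and saturated, then $W_a(\Phi)\approx0$ for every pattern and every bounded $a\ge1$.*

**Proof.** Suppose not. Choose $a$ minimal over all patterns, and let $\Phi$ have $W_a$ appreciable.

*Step 1: $\beta$ takes large values.* Take a random $(N+t)$-flat $B$ with linear part $M^+$, and random affine functions $\ell'=(\ell'_1,\dots,\ell'_t)$ on its domain. Put
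$$F=\mathbb E_\ell(-1)^{\sigma_B(h(\ell)\ell'_1\cdots\ell'_t)},\qquad\Psi=\sum_{\dim E=a}\beta(M^+|_E)\,1[\ell'\text{ is constant along }E].$$
Then $\mathbb E[F\Psi]\approx W_a$ and $\mathbb E\Psi^2=O(1)$.

As a function of $\ell'$, each indicator equals $2^{-at}\sum_{Y\in E^t}\chi_Y$. The fraction of tuples $Y$ that do not span $E$ is $O(2^{-t})$. By orthogonality, they contribute $O(2^{-t/2})$ to $\Psi$ in $L^2$.

By tameness, $F$ has Fourier support in $Z_B^t$. So, for fixed $B$, the spanning tuples contribute at most $\sum_{E\subseteq Z_B}|\beta(M^+|_E)|$ to the inner product. This sum has boundedly many terms.

Take $t$ large. Then, for some constant $\delta>0$, a random $M^+$ has a restriction $U\in V^a$ with $|\beta(U)|\ge\delta$ with appreciable probability. By passing to a random subspace, the same holds for a random $M\in V^N$.

*Step 2: smaller tuples have no effect.* Call an independent tuple $U'\in V^j$ *inert* if, for every pattern, conditioning the first $j$ columns on $U'$ changes the mean by $o(1)$. By minimality of $a$ and Markov's inequality, almost every $M$ has $\beta\approx0$ on all restrictions of dimensions $1,\dots,a-1$, for all patterns. All these restrictions are therefore inert.

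Suppose we condition on $U'$ and also prescribe the linear part of $\ell$ on the first $j$ coordinates. In (5) this prescribes the linear part of $L$ on $U'$. By Proposition 4(b), the conditional mean is at least $\mathbb E\Phi-o(1)$. For inert $U'$, the average over the boundedly many prescriptions is $\approx\mathbb E\Phi$. So each prescription gives a mean $\approx\mathbb E\Phi$.

The second moment in (2) is itself the mean of a pattern. Indeed, it involves two $N$-flats with independent base points and $N-i$ common directions. These are subflats of codimension $i+1$ of one $(N+i+1)$-flat. Their indicators are polynomials of degree $i+1$ in $2i+1$ affine functions, which may be taken random by affine invariance. Placing $U'$ among the common directions prescribes the linear parts of these functions.

Thus, for inert $U'$, the function $\Phi(U',\cdot)$ has the same second moments as $\Phi$, up to $o(1)$. Its weights at levels $1,\dots,a-1$ are therefore $o(1)$.

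*Step 3: a pseudorandom family of tuples.* Let $S$ be the set of $U\in V^a$ with $|\beta(U)|\ge\delta$ and $\sum_{0\ne E\subsetneq\mathbb F_2^a}|\beta(U|_E)|\le\delta/2$. A random $M$ has a restriction in $S$ with appreciable probability.

Put $\psi(U)=\mathbb E[\Phi\mid U]-\mathbb E\Phi$. By Step 2, $\psi\ge-o(1)$. Hence $\beta\ge\delta$ and $\psi\ge\delta/2$ on $S$.

Let $U=(U',U'')\in S$, with $U'\in V^j$ and $0<j<a$. The level $a-j$ component of $\Phi(U',\cdot)$ at $U''$ is the sum of $\beta(U|_E)$ over those $E$ that project onto the last $a-j$ coordinates. It is at least $\delta/2$. By Step 2 and Parseval's identity, an inert $U'$ therefore extends into $S$ with probability $o(2^{-(a-j)N})$.

By overspill there is an infinitesimal $\eta$ such that almost no $M$ has a restriction $U'$ with extension probability above $\eta2^{-(a-j)N}$. Delete from $S$ all members having such a restriction. The remaining set is $GL_a$-invariant and has three properties:

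- (i) Its density is $\rho\asymp2^{-aN}$.
- (ii) For $0<j<a$, every $U'\in V^j$ extends into $S$ with probability $o(2^{-(a-j)N})$.
- (iii) For $q=2,3$, we have $\Pr[U_1,\dots,U_q,\sum_iU_i\in S]=o(2^{-qaN})$.

In (i), the lower bound is the union bound and the upper bound is Parseval's identity.

To prove (iii), use $1_S\le(2/\delta)\psi+o(1)$ on the last tuple. It then suffices to bound $\sum_\lambda|\widehat{1_S}(\lambda)|^q|\widehat\psi(\lambda)|$, where $\lambda\in(V^*)^a$.

For $\Lambda\subseteq V^*$ of bounded dimension, saturation gives $\sum_{0\ne Y\in\Lambda^N}\widehat\Phi(Y)\approx0$. The coefficient $\widehat\Phi(Y)$ depends only on the span of the entries of $Y$. Induction on $\dim\Lambda$ gives $|\widehat\psi(\lambda)|=o(2^{-jN})$ when $\lambda$ has rank $j\ge1$. Also $\widehat\psi(0)=0$. By (ii), the sum of $\widehat{1_S}(\lambda)^2$ over rank $j$ is $O(\rho2^{-(a-j)N})$. Since $|\widehat{1_S}|\le\rho$, property (iii) follows.

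*Step 4: the contradiction.* Let $H$ be spanned by the first $N-1$ coordinates. Let $X(M)$ count the subspaces $E\not\subseteq H$ with $M|_E\in S$. We have
$$\mathbb E\big[(\Phi-\mathbb E[\Phi\mid M|_H])X\big]\ge\#\{E\not\subseteq H:\dim E=a\}\cdot\rho\delta/2,$$
which is appreciable.

Fix $M|_H$ and take Fourier transforms in the last column. As a function of that column, $\Phi$ is an average of convolutions of $\pm1$-valued functions, so its Fourier $\ell^1$ norm is at most $1$. It follows that $\mathbb E\sum_{\mu\ne0}\widehat X(\mu)^4$ is appreciable.

On the other hand, $\mathbb E\sum_\mu\widehat X(\mu)^4$ is the mean of the product of $X$ at four last columns summing to zero. It is a sum, over quadruples of distinct subspaces $E_1,\dots,E_4\subseteq\mathbb F_2^{N+2}$, of the probability that all four restrictions lie in $S$. Independent quadruples contribute at most $(\mathbb EX)^4\le\mathbb E\widehat X(0)^4$.

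There are $O(2^{sN})$ quadruples with span of dimension $s$. We show that each dependent one has probability $o(2^{-sN})$. Exposing the restrictions in any order gives $O(2^{-sN})$, by (i) and (ii). We gain a factor $o(1)$ if some $E_i$ meets a sum of others in a nonzero proper subspace of $E_i$.

If that never happens, take a minimal dependent subfamily. It has three or four members. One member lies in the direct sum of the others and projects isomorphically onto each. After a choice of bases, (iii) supplies the factor $o(1)$.

Therefore $\mathbb E\sum_{\mu\ne0}\widehat X(\mu)^4=o(1)$, a contradiction. ∎

**Claim 10.** *If $f\in\mathcal A_m$ satisfies the conclusion of Claim 9, then $f$ is a polynomial of degree less than $m$ plus a sparse function.*

**Proof.** Put $p=\operatorname{adv}_m(f)=e^{-2\kappa}$ and $\varphi(x,M)=(-1)^{\Delta_Mf(x)}$ for $M\in V^m$. Apply (2) to the pattern $c=0$, $h=1$. It shows that $|\mathbb E_x(-1)^{\Delta_Mf(x)}|\approx\sqrt p$ for almost every $M\in V^{m-1}$.

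*Local structure.* Let $G$ be $\pm1$-valued, and take its derivatives multiplicatively. Suppose $|\mathbb E\Delta_{a_1,\dots,a_j}G|\approx\theta$ almost everywhere, with $j$ bounded and $\theta$ appreciable.

For almost every $g=\Delta_{a_2,\dots,a_j}G$, the function $a_1\mapsto\mathbb E\Delta_{a_1}g=\sum\widehat g(\lambda)^2\chi_\lambda(a_1)$ has almost constant square. Its coefficients are nonnegative, so exactly one is appreciable. The function is thus $\approx\theta\chi_\lambda$ almost everywhere.

Consequently the sign of $\mathbb E\Delta_{a_1,\dots,a_j}G$ is almost everywhere a character in each variable. Split each $a_i$ as $b_i+(a_i+b_i)$ and multiply the $2^j$ resulting signs. This product is almost surely independent of the random $b_i$. It defines a multilinear form that gives the original sign almost everywhere. The form is $GL_j$-invariant, hence alternating.

Multiply $G$ by the phase of a polynomial with this top form. Now the character $\chi_\lambda$ is trivial, so $|\mathbb E\Delta_{a_2,\dots,a_j}G|\approx\sqrt\theta$, and we may repeat the argument with $j-1$.

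Fix a bounded $c\ge2$ and put $\rho=p^{2^{-c}}$. For almost every $M\in V^{m-c}$ we obtain $(-1)^{\Delta_Mf}=(-1)^P\nu$. Here $\deg P<c$, and almost every $j$-fold derivative of $\nu$ has mean $\approx\rho^{2^j}$, for $0\le j<c$.

Let $\varphi_c(x,M)$ be the mean of $\varphi$ over the remaining $c$ directions. Averaging over them one at a time gives
$$\varphi_c(x,M)\approx\rho^{2^c-1}\nu(x).\tag{6}$$
So $\nu=\operatorname{sign}\varphi_c$ is a function of $(m-c)$-flats. It is negative with probability $\approx(1-\rho)/2=\kappa2^{-c}+O(4^{-c})$. On almost every $m$-flat, $\varphi$ is the product of $\nu$ over the $2^c$ parallel subflats.

*Locating the noise.* Let $\pi(x)=\mathbb E_M\varphi(x,M)$ and $\mathcal E=\{x:\pi(x)<0\}$. By (6), $\sum_aW_a(\varphi)2^{-ac}\approx p^2\exp(4\kappa2^{-c})$ for every $c$. Hence $W_1(\varphi)\approx4\kappa p^2$. Level one consists of points and directions, and by Claim 9 the directions contribute $o(1)$. Thus
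$$2^m\,\mathbb E(\pi-p)^2\approx4\kappa p^2.\tag{7}$$

Next, $\varphi_c^2$ has variance $o(1)$, so its level one weight is $o(1)$. Outside a set of measure $o(2^{-m})$ we therefore have $\mathbb E_M\varphi_c(x,M)^2\approx p^2/\rho^2$. By overspill, one such set serves for all bounded $c$. Also $\operatorname{Var}_M\varphi_c(x,M)\le2^{-c}$, by (2). For $x$ outside the exceptional set it follows that
$$|\pi(x)|\approx p,\qquad\Pr_M[\nu(x,M)\ne\operatorname{sign}\pi(x)]=O(2^{-c}).\tag{8}$$

Finally, repeat the computation of Proposition 4(b) on a random $(m+1)$-flat, now with $e$ a point sent to $x$. It gives $p-\pi(x)=2\Pr[z=e\mid x]+O(2^{-m})$. By symmetry among the points, $\Pr[z=e]\le2^{-m-1}$ when $x$ is random. So $\mathbb E|\pi-p|=O(2^{-m})$.

The points with $\pi\approx p$ therefore contribute $o(1)$ to (7). Hence $\mathcal E$ has density $(\kappa+o(1))2^{-m}$.

*Removing the noise.* Let $X$ count the points of $\mathcal E$ on a random $(m-c)$-flat. Then $\mathbb EX\approx\kappa2^{-c}$. Pairwise independence gives $\Pr[X\ge2]=O(4^{-c})$, and (8) gives $\Pr[X\ge1,\nu=1]=O(4^{-c})$.

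Comparing with $\Pr[\nu=-1]$, we get $\Pr[\nu\ne(-1)^X]=O(4^{-c})$. A union bound over $2^c$ subflats gives $\operatorname{adv}_m(f+1_{\mathcal E})\ge1-O(2^{-c})$. Since $c$ is arbitrary, (T1) finishes the proof. ∎

**Proof of Lemma 5.** By overspill it suffices to prove the conclusion for every unbounded $C\le k$. Put $m=k+s(\epsilon/2)$. Enumerate the patterns, choose positive weights $w_i$ with sum $\epsilon/4$, and set
$$\Pi(f)=\operatorname{adv}_k(f)+\sum_iw_i\,\mathbb E\Phi_i.$$
Let $\Pi_j$ be the largest value of $\Pi$ on a restriction of $f$ of codimension at most $j$. This sequence is bounded and nondecreasing. So $\Pi_{j+\lfloor\sqrt C\rfloor}\approx\Pi_j$ for some $j\le C-\sqrt C$. Let $f'$ attain $\Pi_j$.

We have $\operatorname{adv}_k(f')\ge\epsilon/2$, so $f'$ is tame at $m$. Now average over the cosets of a subspace of bounded codimension. By (5) and Proposition 4(c), no term of $\Pi(f')$ decreases appreciably. By the choice of $j$, their sum does not increase appreciably. So $f'$ is saturated, and Claims 9 and 10 apply. ∎

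### 3.2 Lemma 6: When the top form is biased

Write $\iota$ for contraction. For a zoom $Z=(U,W)$, let $\omega_Z$ be the form $\iota_U\omega$ on $W/U$. By (T2) and Proposition 4(b), $\operatorname{bias}(\omega_Z)\ge\operatorname{bias}(\omega)-o(1)$ when $Z$ has bounded order. Say that $Z$ *kills* $\omega$ if $\omega_Z=0$.

**Claim 11.** *If $\omega$ is biased of degree $D$, then killing zooms of bounded order cover an appreciable fraction of the $(D-1)$-dimensional subspaces.*

**Proof.** Let $\omega\ne0$ have bias $\beta\ge\epsilon$. As in Claim 8, $\omega$ is nonzero with probability above $1/4$, so $\beta<1/2$.

Adjacent vertices $A_1,A_2$ satisfy $\iota_{A_1}\omega=\iota_{A_2}\omega$ with probability $\approx\beta$. By (2), both contractions vanish with probability at most $\beta^2+\beta(1-\beta)/2+o(1)$. So they are equal and nonzero with probability at least $\epsilon/4-o(1)$.

Apply (T4), with $\alpha=\epsilon/8$, to the small sets $S_\lambda=\{A:\iota_A\omega=\lambda\}$ for $\lambda\ne0$. While the remainder of some $S_\lambda$ has density at least $\eta$ in a zoom $Z$ of order at most $r$, remove its intersection $S_Z$ with that zoom. The removed pieces are disjoint, and their total measure is at least $\epsilon/16-o(1)$.

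Consider such a zoom $Z=(U,W)$. The form $\lambda$ vanishes on an $\eta$ fraction of its members, and hence on $W$. Choose $W_0\supsetneq W$ with $W=W_0\cap\ker\lambda$. Then
$$\operatorname{bias}(\omega_Z)\approx\Pr_{A\in Z}\big[\iota_A\omega|_{W_0}\in\{0,\lambda|_{W_0}\}\big]\ge\operatorname{bias}(\omega_{(U,W_0)})+\eta-o(1)\ge\beta+\eta/2,$$
where the first inequality uses (T2).

We may therefore use downward induction on the bias, in steps of $\eta/2$. It gives a union $T$ of killing zooms of bounded order that has density at least a constant $c>0$ in every such $Z$.

Consider the reversible walk that passes to a random subspace of codimension $t$ and extends it at random. From any $A\in Z$, both moves respect $Z$ with probability at least $2^{-rt-1}$. Conditioned on this, it is the same walk on $Z$.

By (2), for large $t$ this conditioned walk reaches $T$ with probability at least $c/2$ from all but an $\eta/2$ fraction of $Z$. Those starting points include half of $S_Z$. The pieces $S_Z$ are disjoint and the walk preserves measure, so $T$ has appreciable measure. ∎

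Suppose $V=A\oplus H$ with $\dim A=D$. Contraction into the volume form of $A$ identifies $\Lambda A$ with $\Lambda A^*$, and hence $\Lambda(A\oplus H^*)$ with $\Lambda V^*$. An element of $\Lambda^pA\otimes\Lambda^qH^*$ has *bidegree* $(p,q)$ and *charge* $p-q$. The form $\omega$ becomes an element $T$ of charge zero.

Contraction by $u+w\in A\oplus H$ becomes $\iota_w+u$, where $u$ acts by multiplication. Likewise, multiplication by $y+\lambda\in A^*\oplus H^*$ becomes $\iota_y+\lambda$.

**Claim 12.** *For some such decomposition and some bounded $r=a+b$, an appreciable fraction of the tuples $z\in H^a\times(A^*)^b$ admit an equation*
$$\prod_{i=1}^r(\iota_{z_i}+\ell_i)\,T=0,\tag{9}$$
*where $\ell_i$ has bidegree $(1,0)$ for $i\le a$ and $(0,1)$ for $i>a$.*

**Proof.** Extend the subspaces of Claim 11 at random. This shows that an appreciable fraction of the $D$-dimensional subspaces $A'$ lie in a killing zoom with fixed $\dim U=a$ and $\operatorname{codim}W=b$. Choose one such zoom for each $A'$.

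Let $t=r+2$. Choose at random $A$, $H$, vectors $h_1,\dots,h_t\in H$, and forms $\alpha_1,\dots,\alpha_t\in(V/H)^*=A^*$. Let $A'$ be the graph of $\sum\alpha_i\otimes h_i$. Then $A'$ is uniform. Given $A'$ and $H$, the $h_i$ and $\alpha_i$ are still uniform.

The $H$-component of $u\in U$ is $\sum\alpha_i(u)h_i$. The $A^*$-component of $\lambda\in W^\perp$ is $\sum\lambda(h_i)\alpha_i$. For bases of $U$ and $W^\perp$, both coefficient matrices have full rank with probability at least $1/2$. Fix their most popular full-rank value. The corresponding combinations $z$ of the $h_i$ and $\alpha_i$ are uniformly distributed, and with appreciable probability they come from a killing zoom. Equation (9) says that this zoom kills $\omega$. Finally, fix $A$ and $H$ by averaging. ∎

**Free variables.** Call a family of bihomogeneous forms of bounded positive degree *regular* if no nontrivial finite combination of members of one bidegree is biased. By (T2), a form of bidegree $(p,q)$ is biased exactly when its restriction to $(A^*)^p\times H^q$ is biased. We need three facts.

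First, a maximal regular family generates all forms of bounded degree under sums, products and divided powers. This follows from (T3) by induction on the degree. So the bounded-degree components of $T$ are divided-power polynomials in a countable regular family $\mathcal X$.

Second, the values of finitely many members of a regular family, on all subsets of the appropriate bidegree of boundedly many random vectors, are jointly equidistributed. To see this, take a nontrivial combination $\sum_S\alpha_S(v_S)$, and choose $S$ maximal with $\alpha_S\ne0$. Cauchy–Schwarz in the variables of $S$ bounds its bias by $\operatorname{bias}(\alpha_S)^{2^{-|S|}}=o(1)$.

Third, a regular family satisfies no nontrivial divided-power relation. Here linear variables have square zero and no higher divided powers. By the second fact, a relation would hold for all forms of the same bidegrees in every bounded dimension. It fails for sums of sufficiently many monomials on disjoint variables.

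Write $\partial_i=\iota_{z_i}$ and $\partial_S=\prod_{i\in S}\partial_i$. By the second fact, for almost every $z$ the forms $\partial_S\alpha$ of positive degree, with $\alpha\in\mathcal X$, again form a regular family. We omit those that vanish for reasons of bidegree. The $\partial_S\alpha$ of degree zero form a sequence $\tau(z)$ of independent uniform bits.

Move the derivatives in (9) to the right, to obtain
$$\sum_{S\subseteq[r]}p_S\,\partial_ST=0.\tag{10}$$
Here $p_{[r]}=1$, and $p_S$ is a polynomial in the $\ell_i$ with $i\notin S$. After adjoining at most $r$ further linear variables to the regular family, each $\ell_i$ is a finite sum of linear variables. There are countably many possible formal expressions $(p_S)$. Fix one that occurs on a set $\mathcal Z$ of tuples $z$ of positive outer measure.

Let $\mathsf T$ be the formal series in $\mathcal X$ given by the bounded-degree components of $T$. By freeness, $\mathsf T$ solves (10) formally for a set of sequences $\tau$ of positive measure. This set has density above $1-2^{-r}$ in some cylinder $\Omega$, which fixes finitely many bits.

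Each coefficient of (10) is a polynomial of degree at most $r$ in $\tau$. A nonzero such polynomial is nonzero with probability at least $2^{-r}$. So $\mathsf T$ solves (10) for *every* $\tau\in\Omega$. Call a series in $\mathcal X$ with this property a *solution*.

**Claim 13.** *A solution of a given charge is determined by its components of degree at most $J$, for a constant $J$ depending on the charge. The series $\mathsf T$ involves finitely many variables, and substituting the actual forms into it gives $T$ in all degrees.*

**Proof.** The lowest component of a nonzero solution is killed by $\partial_{[r]}$ whenever $\tau(z)\in\Omega$. A random vector of $H$ kills a nonzero form of bidegree $(p,q)$ with probability at most $2^{-q}$. A random vector of $A^*$ does so with probability at most $2^{-p}$. Since the charge is fixed and $\Omega$ has positive measure, the degree of that component is at most a constant. Apply this to the difference of two solutions.

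Let $F\subseteq\mathcal X$ be a finite set containing the variables involved in the components of $\mathsf T$ of degree at most $J$, in the $p_S$, and in the definition of $\Omega$. Let $\mathsf T'$ be obtained by setting all other variables to zero.

Setting those variables and their derivatives to zero commutes with the $\partial_i$ when $\tau$ vanishes outside $F$. So $\mathsf T'$ solves (10) for such $\tau\in\Omega$. Its equation does not involve the other bits, so $\mathsf T'$ is a solution. Hence $\mathsf T'=\mathsf T$.

A series in finitely many variables can be evaluated in each factor of the ultraproduct, since the exterior algebra there has finite dimension. Let $T^*$ be the result. Both $T$ and $T^*$ satisfy (10) for $z\in\mathcal Z$. If $T\ne T^*$, then the lowest component of $T-T^*$ has bidegree $(j,j)$ with $j$ unbounded. It is killed by $\partial_{[r]}$ for all $z\in\mathcal Z$, which the bound above rules out. ∎

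**Claim 14.** *Over a field of bounded size, $T$ is the charge zero part of a bounded sum $\sum_cR_c\exp Q_c$, where each $Q_c$ has degree two and each $R_c$ has bounded degree.*

**Proof.** For nonlinear $\alpha\in F$, let $\mathsf D_\alpha$ be the formal partial derivative. It sends $\gamma_\mu(\alpha)$ to $\gamma_{\mu-1}(\alpha)$ and treats all other variables, including the derivatives of $\alpha$, as constants. It commutes with the $\partial_i$ and with the $p_S$, so it preserves solutions.

Let $\mathcal D=\overline{\mathbb F}_2[\mathsf D_\alpha]$, graded by the charges of the $\alpha$. Let $\mathfrak a\subseteq\mathcal D$ be the annihilator of $\mathsf T$, which is a graded ideal. By Claim 13, each graded piece $(\mathcal D/\mathfrak a)_e$ has finite dimension.

Series in the nonlinear variables are the linear functionals on $\mathcal D$, where the pairing is to differentiate and take the constant term. Let $\mathfrak m_c$ be the maximal ideal of a point $c$. The functionals that vanish on a power of $\mathfrak m_c$ are the series $R\exp(\sum c_\alpha\alpha)$, with $R$ a divided-power polynomial.

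Call $c$ *balanced* if its nonzero coordinates either all have charge zero or include both signs. Take a nonzero $\xi\in(\mathcal D/\mathfrak a)_e$. Its annihilator is a proper graded ideal, so it has a zero $c$. The zero set is closed and invariant under scaling by charge. If only one sign occurs in $c$, we may therefore set the charged coordinates to zero. So we may take $c$ balanced.

The element $\xi$ is nonzero in the localization at $c$. By Krull's intersection theorem, $\xi\notin\mathfrak a+\mathfrak m_c^j$ for some $j$. Thus the functionals above, at balanced zeros of $\mathfrak a$, span the dual of $(\mathcal D/\mathfrak a)_e$.

Expand $\mathsf T$ in its finitely many linear variables. Each coefficient belongs to one of these duals. So $\mathsf T$ is the charge zero part of a finite sum $\sum_cR_c\exp(\sum c_\alpha\alpha)$ over balanced zeros of $\mathfrak a$. The finitely many scalars involved lie in a finite field.

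It remains to show that $c_\alpha=0$ when $\alpha$ has bidegree $(p,q)$ with $p+q\ge3$. Suppose not, and assume $q\ge1$ by symmetry. If $p\ge1$, put $\alpha'=\alpha$. If $p=0$, balance supplies a nonlinear $\alpha'$ of positive charge with $c_{\alpha'}\ne0$, and its first degree is then at least $2$.

Extract from (10) the coefficient of the monomial $\prod_{i\le a}\partial_i\alpha\prod_{i>a}\partial_i\alpha'$ in the new variables. The variables $\partial_i\alpha$ are nonlinear, so they cannot come from $p_S$. This forces $S\supseteq[a]$. Then $p_S$ involves only variables of bidegree $(0,1)$, and no $\partial_i\alpha'$ with $i>a$ has that bidegree. This forces $S=[r]$.

The coefficient is therefore $\mathsf D_\alpha^a\mathsf D_{\alpha'}^b\mathsf T$, and it must vanish. So $c_\alpha^ac_{\alpha'}^b=0$, a contradiction. ∎

**Proof of Lemma 6.** We translate each $R_c\exp Q_c$ back to $\Lambda V^*$, using the classical normal form of a pure spinor. Split $Q_c=Q_{20}+Q_{11}+Q_{02}$ by bidegree.

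In a suitable basis, $Q_{20}=\sum e_{2i-1}e_{2i}$. So $\exp Q_{20}$ corresponds to $\exp(\sum e^*_{2i-1}e^*_{2i})$ times the product of the remaining $e_i^*$. If $Q_{11}=\sum e_i\eta_i$, then $\exp Q_{11}$ acts as the substitution $e_i^*\mapsto e_i^*+\eta_i$. The factor $\exp Q_{02}$ acts by multiplication. Altogether, $\exp Q_c$ corresponds to a form $\ell_1\cdots\ell_j\exp Q$.

The factor $R_c$ acts as a sum of products of boundedly many multiplications and contractions. By the Leibniz rule, the degree $D$ part of the result has the shape (1). ∎

### 3.3 Lemma 7: From Pfaffians to binary digits

**Proof of Lemma 7.** Let $K$ be the field given by Lemma 6. Let $\pi:K\to\mathbb F_2$ be linear with $\pi(1)=1$. Since $\mathcal A_N\cap\mathcal G$ is a vector space, it suffices to treat the image under $\pi$ of one form (1).

Write $Q=\sum_{v\le r}\theta_vQ_v$, where the $\theta_v$ are a basis of $K$ and the $Q_v$ are defined over $\mathbb F_2$. Let $q_v$ be the integer sum of the monomials of $Q_v$. For constants $c_i\in K$ and integers $c'_v\ge0$, put
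$$\Pi(x)=\prod_{i\le j}\big(1+s_i(\ell_i(x)+c_i)\big)\prod_{v\le r}(1+\theta_vt)^{q_v(x)+c'_v},$$
where $t$ and the $s_i$ are formal variables with $s_i^2=0$.

The coefficient $\Pi_{I,\mu}$ of $s^It^\mu$ has degree at most $|I|+2\mu$ and top form $\bigwedge_{i\in I}\ell_i\wedge\gamma_\mu(Q)$. Regard each $R_{I,\mu}$ as a polynomial. Then
$$g=\pi\Big(\sum_{I,\mu}R_{I,\mu}\Pi_{I,\mu}\Big)$$
has the required top form.

*For every choice of constants, $g\in\mathcal A_N$.* We may assume $e=D-N\ge0$. Restrict to an $(N+1)$-flat $x=x_0+My$.

In the integer multilinear expansion of a $\{0,1\}$-valued affine function, the coefficient of $y^S$ is divisible by $2^{|S|-1}$. So, for $|S|\ge2$, the coefficient of $y^S$ in $q_v$ is divisible by $2^{|S|-2}$. For $S=\{a,b\}$ it equals $Q_v(Me_a,Me_b)$ modulo $2$.

Give each $s_i$ weight $1$ and $t$ weight $2$. It follows that
$$\Pi=u\prod_{S\ne\emptyset}(1+\varepsilon_Sy^S),$$
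where $u$ and the $\varepsilon_S$ are series independent of $y$, and all terms of $\varepsilon_S$ have weight at least $\max(1,2|S|-2)$.

Expand the product using $y_a^2=y_a$, and group the chosen sets into connected components. The coefficient of $y^S$ is $u$ times the sum, over partitions of $S$, of the products $\prod w_{S'}$ over the blocks $S'$. Here $w_{S'}$ sums over the connected hypergraphs on $S'$, and so it too has weight at least $\max(1,2|S'|-2)$.

The only terms of $w_{S'}$ with weight exactly $|S'|$ are $\sum_is_i\ell_i(Me_a)$ for $S'=\{a\}$, and $tQ(Me_a,Me_b)$ for $S'=\{a,b\}$. Call these terms *plain*. For any other term, the weight exceeds $|S'|$ by at least $|S'|/3$.

Consider the coefficient of $s^It^\mu y^S$, where $|S|\ge|I|+2\mu-e=N-\deg R_{I,\mu}$. The total excess weight is at most $e$. So $u$ and the non-plain terms use at most $3e$ indices of $S$ and at most $4e$ indices of $I$. Fix them. The sum over the plain terms is then zero or a principal Pfaffian of the alternating matrix
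$$\begin{pmatrix}\big(Q(Me_a,Me_b)\big)_{a,b}&\big(\ell_i(Me_a)\big)_{a,i}\\ \big(\ell_i(Me_b)\big)_{i,b}&0\end{pmatrix},$$
with boundedly many indices omitted. All these Pfaffians vanish if the matrix has corank at least a suitable constant $\rho$. In that case $g$ has degree less than $N$ on the flat, so $\sigma_B^1=0$.

This event has appreciable probability. Expose the last $2\rho$ columns of $M$ one at a time. Each changes the corank by one, so we are done if it starts at $3\rho$ or more. Otherwise, the corank increases whenever the new row is orthogonal to the current radical. That is a homogeneous linear condition on the new column, of probability at least $|K|^{-5\rho}$. By (3), $g\in\mathcal A_N$.

*For some choice of constants, $g\in\mathcal G$.* Choose the $c_i$ uniformly in $K$. Choose the $c'_v$ uniformly modulo a power of two greater than $D$. Fix $x$.

If $j$ is unbounded, then almost surely unboundedly many of the $\ell_i(x)+c_i$ vanish. Each $I$ omits boundedly many indices, so $g(x)=0$. By averaging, some choice of constants makes $g$ vanish almost everywhere.

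If $j$ is bounded, then $g$ is digital, because $\Pi_{I,\mu}$ uses only the digits with $2^i\le\mu\le D/2$.

Suppose in addition that $k$ is generic. There are boundedly many values of $\mu$. Each satisfies $2\mu=k+O(1)$, and so has unboundedly many ones. Fix a bounded $L$ with $2^L\ge r$. Let digit $i\ge L$ of $\mu$ be $1$, and suppose that digits $i-L,\dots,i$ of every $q_v(x)+c'_v$ vanish. Then the second product in $\Pi$ is a polynomial of degree less than $2^i$ times a series in $t^{2^{i+1}}$. Its coefficient of $t^\mu$ is zero.

This event has probability $2^{-r(L+1)}$, and well-separated positions $i$ give independent events. So again $g(x)=0$ almost surely, and some choice of constants makes $g$ vanish almost everywhere. ∎

## References

- [AKKLR] N. Alon, T. Kaufman, M. Krivelevich, S. Litsyn, D. Ron. Testing Reed–Muller codes. *IEEE Trans. Inform. Theory*, 2005.
- [BKSSZ] A. Bhattacharyya, S. Kopparty, G. Schoenebeck, M. Sudan, D. Zuckerman. Optimal testing of Reed–Muller codes. arXiv:0910.0641.
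- [BSST] A. Berger, A. Sah, M. Sawhney, J. Tidor. Non-classical polynomials and the inverse theorem. arXiv:2107.07495.
- [CY] Q. Chen, K. Ye. Partition rank and analytic rank over finite field. arXiv:2611.30721.
- [ESS] D. Erman, S. Sam, A. Snowden. Big polynomial rings and Stillman's conjecture. *Invent. Math.*, 2019.
- [GGMT] W. T. Gowers, B. Green, F. Manners, T. Tao. On a conjecture of Marton. *Ann. of Math.*, 2025.
- [GP] B. Green, S. Peluse. A polynomial inverse theorem for the $U^4(\mathbf F_p^n)$-norm. arXiv:2612.13906.
- [GT] B. Green, T. Tao. The distribution of polynomials over finite fields, with applications to the Gowers norms. arXiv:0711.3191.
- [HSS] E. Haramaty, A. Shpilka, M. Sudan. Optimal testing of multivariate polynomials over small prime fields. *SIAM J. Comput.*, 2013.
- [KM] T. Kaufman, D. Minzer. Improved optimal testing results from global hypercontractivity. *FOCS*, 2022.
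- [KMS] S. Khot, D. Minzer, M. Safra. Pseudorandom sets in Grassmann graph have near-perfect expansion. *Ann. of Math.* 198, 2023.
- [LMS] S. Lovett, R. Meshulam, A. Samorodnitsky. Inverse conjecture for the Gowers norm is false. arXiv:0711.3388.
- [Lov] S. Lovett. The analytic rank of tensors and its applications. *Discrete Analysis*, 2019.
- [Mil19] L. Milićević. Polynomial bound for partition rank in terms of analytic rank. arXiv:1902.09830.
- [Mil26] L. Milićević. A quasipolynomial inverse theorem for the $U^k(\mathbb F_p^n)$ norm in the high characteristic. arXiv:2609.33733.
- [Sam] A. Samorodnitsky. Low-degree tests at large distances. arXiv:math/0604353.
- [TZ] T. Tao, T. Ziegler. The inverse conjecture for the Gowers norm over finite fields in low characteristic. arXiv:1101.1469.

## A Tightness of main theorem

The case $i=1$ of the following theorem appears in [BKSSZ], which builds on [GT, LMS].

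**Theorem 15.** *For every $i\ge1$ there is an $\epsilon>0$ with the following property. For all large $d$ such that $d+i$ is a power of two, and all sufficiently large $n$, some $f:\mathbb F_2^n\to\mathbb F_2$ has $\operatorname{adv}_{d+1}(f)\ge\epsilon$ and $\delta_d(f)\ge1/2-o_{n\to\infty}(1)$.*

**Proof.** Put $D=d+i$. Let $q=\sum_{a<b}x_ax_b\in\mathbb Z$, and let $f=\binom q{D/2}\bmod2$. Apply the first half of the proof of Lemma 7 with $K=\mathbb F_2$, $j=0$ and $N=d+1$. It bounds the advantage from below in terms of $i$ alone.

A set of size $D$ has an odd number of perfect matchings. So the degree $D$ part of $f$ is the elementary symmetric polynomial $S_D$. Since $D$ is a power of two, $\delta_{D-1}(S_D)\to1/2$ as $n\to\infty$ [GT, Theorem 11.3]. Finally, $\delta_d(f)\ge\delta_{D-1}(f)=\delta_{D-1}(S_D)$. ∎
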